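\documentclass[10pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\newtheorem{fact}[thm]{Fact}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Scal}{\mathcal{S}}
\newcommand{\Ical}{\mathcal{I}}
\newcommand{\Forb}{\mathrm{Forbid}}

\begin{document}

\title{The sharp exponent for forbidden cross intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $0<p\le p'<1$ and $0\le \ell<n$. Let $M$ be the maximum of the product $\mu_p(\F)\,\mu_{p'}(\G)$
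of biased measures over all $\F,\G\subseteq\{0,1\}^n$ such that $|A\cap B|\neq\ell$ for $A\in\F$, $B\in\G$.
We prove that
\[ \sqrt{M}\le \sqrt{L}+\sqrt{W}, \]
where $L$ and $W$ are explicit bounds for pairs whose intersections are all smaller, respectively all larger,
than $\ell$. This is attained up to a factor $O(1+\ln(1/M))$, uniformly in all parameters. It therefore gives the
sharp exponent in the two-family Frankl--R\"odl theorem, and it improves the subgaussian estimate of Dodos and
Karamanlis. For $p'\le\frac14$, and for the uniform measure, $M$ is within a factor $2$, respectively $4$,
of the larger of the two one-sided maxima. We also show that the largest family with no intersection of size
$\lfloor n/4\rfloor$ has $(1.9378\ldots+o(1))^n$ members.
\end{abstract}

\maketitle
\tableofcontents


\section{Introduction} \label{sec1}

How large can a family of subsets of $[n]\coloneqq\{1,\dots,n\}$ be, if no two of its members meet in exactly
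$\ell$ points? If all intersections are required to be larger than $\ell$, then the answer is given by Katona's theorem
\cite{Ka64} and, for families of $k$-element sets, by the theorem of Ahlswede and Khachatrian \cite{AK97}.
Much less is known when a single value is excluded; the survey \cite{El22} gives an account of both problems.

\subsection{The Frankl--R\"odl theorem and related results} \label{subsec1.1}

Frankl and F\"uredi \cite{FF84} answered the question for fixed $\ell$ and large $n$. For $\ell$ proportional to $n$,
Frankl and R\"odl \cite{FR87} obtained an exponential saving over $2^n$. In the case $\ell=\lfloor n/4\rfloor$,
proposed by Erd\H{o}s, their bound is $1.99^n$, whereas Katona's family has about $1.9378^n$ members.

The theorem of Frankl and R\"odl is really about two families. Identify $\{0,1\}^n$ with the power set of $[n]$, and let
$\mu_p$ be the \emph{$p$-biased measure}, which gives mass $p^{|A|}(1-p)^{n-|A|}$ to the set $A$. For $0<p\le p'<1$ put
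\begin{equation} \label{e1.1}
M\coloneqq \max\big\{\mu_p(\F)\,\mu_{p'}(\G): \F,\G\subseteq\{0,1\}^n, \ |A\cap B|\neq\ell
\text{ for all } A\in\F,\ B\in\G\big\}.
\end{equation}
By \cite[Theorem 1.5]{FR87}, $M$ is exponentially small in $n$ if $p=p'\le\frac12$ is fixed and
$\varepsilon n\le\ell\le(p-\varepsilon)n$. (Keevash and Long \cite{KL17} found another proof for one family.)
The best general estimate that we know of is due to Dodos and Karamanlis \cite[Theorem 1.1]{DK}:
if $p\le p'\le\frac12$ and $\ell\le pn$, then
\begin{equation} \label{e1.2}
M\le 2\exp\Big(-\frac{\tau^2}{58^2\,pn}\Big), \quad \text{where } \tau\coloneqq\min\{\ell,pn-\ell\}.
\end{equation}
They showed that this exponent has the right order of magnitude in several regimes, and they left open whether it does
so when $\ell=o(pn)$ and $p'<1-p$ \cite[Remark 8.3]{DK}.

For families of $k$-element sets the question is known as the Erd\H{o}s--S\'os problem. Frankl and Wilson \cite{FW81}
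proved the bound $\binom{n}{k-\ell-1}$ when $k\ge 2\ell+1$ and $k-\ell$ is a prime power. Exact results, for $\ell$ fixed
or a small power of $k$, appear in \cite{EKL24,KLi21,KZ24}. We also mention the recent preprint \cite{IGPBF} on the
double-cap conjecture, which treats the analogous question for orthogonality on the sphere by variational methods.

\subsection{The main estimate} \label{subsec1.2}

There are two evident ways to avoid the value $\ell$: all intersections may be smaller than $\ell$, or all may be larger.
Let $M^<$ and $M^>$ denote the corresponding maxima in \eqref{e1.1}, so that $M\ge\max\{M^<,M^>\}$.
Our results say that nothing substantially better is possible. Throughout, $q\coloneqq 1-p$, $q'\coloneqq 1-p'$ and
\begin{equation} \label{e1.3}
\kappa(s)\coloneqq \frac{(q+ps)(q'+p's)}{s}=pp's+(pq'+qp')+\frac{qq'}{s} \qquad (s>0).
\end{equation}

\begin{thm} \label{main}
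Let $0<p\le p'<1$, let $0\le\ell<n$ be integers, and set
\[ L\coloneqq\sum_{j<\ell}\binom{n}{j}p^jq^{n-j} \quad\text{ and }\quad
W\coloneqq\inf_{s\ge1}\, s^{-(\ell+1)}\max\{1,\kappa(s)\}^n. \]
\begin{enumerate}
\item[(i)] If $\F,\G\subseteq\{0,1\}^n$ satisfy $|A\cap B|\neq\ell$ for all $A\in\F$ and $B\in\G$, then
\begin{equation} \label{e1.4}
\sqrt{\mu_p(\F)\,\mu_{p'}(\G)}\le\sqrt{L}+\sqrt{W}.
\end{equation}
\item[(ii)] We have $M^<=L$ and $M^>\ge W\big/\big(700\,(5+\ln(1/W))\big)$.
\end{enumerate}
Consequently, with $\Lambda\coloneqq\max\{L,W\}$,
\begin{equation} \label{e1.5}
\frac{\Lambda}{700\,\big(5+\ln(1/\Lambda)\big)}\le M\le 4\Lambda.
\end{equation}
\end{thm}

Thus $\ln M=(1+o(1))\ln\Lambda$ whenever $\Lambda\to0$, no matter how $n,p,p',\ell$ vary. The infimum defining $W$ is
computed in Lemma \ref{l8.1}. For example, with $H$ the binary entropy function,
\begin{equation} \label{e1.6}
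W=\Big(\frac{pp'}{qq'}\Big)^{\ell+1} \ \text{ if } \ell+1\le(1-p-p')n, \qquad
W=4^{-n\left(1-H\left(\frac12+\frac{\ell+1}{2n}\right)\right)} \ \text{ if } p=p'=\tfrac12.
\end{equation}
In the subgaussian form \eqref{e1.2}, the theorem replaces $58^2$ by the best possible constant.

\begin{cor} \label{c1.2}
If\, $0<p\le p'\le\frac12$ and\, $0\le \ell\le pn$, then $M\le 4\exp\big(-\frac{\tau^2}{2pn}\big)$.
The constant $2$ cannot be decreased.
\end{cor}

\begin{rem} \label{r1.3}
Theorem \ref{main} settles the question in \cite[Remark 8.3]{DK}. If $p+p'<1$, then the choice $s=qq'/(pp')$ gives
$W\le(pp'/qq')^{\ell+1}$. So, if $\ell=o(pn)$, $\ell\to\infty$ and $p+p'$ stays bounded away from~$1$, then $\ln(1/M)$ is at least of
order $\ell$. The exponent in \eqref{e1.2} is $o(\ell)$ in this regime, and is therefore not optimal.
\end{rem}

For sparse measures, and for the uniform measure, we can also remove the logarithmic factor that separates
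$M$ from the one-sided maxima.

\begin{thm} \label{t1.4}
Let $0<p\le p'\le\frac12$, and let $0\le\ell<n$ be integers.
\begin{enumerate}
\item[(i)] If\, $16pp'q'\le q$ (in particular, if $p'\le\frac14$ or $p\le\frac15$), then $M\le M^<+M^>$.
\item[(ii)] If\, $p=p'=\frac12$, then $\sqrt{M}\le\sqrt{M^<}+\sqrt{M^>}$.
\end{enumerate}
\end{thm}

The method also gives an asymptotic solution of the problem of Erd\H{o}s. Let $K(n,t)$ be the largest size of a family in
$\{0,1\}^n$ all of whose intersections have at least $t$ points; its value is recalled in \eqref{e2.6}.
Let $\rho_0\approx 0.294$ be the root in $(0,\frac12)$ of the equation $2H\big(\frac{1+\rho}{2}\big)=1+H(\rho)$.

\begin{cor} \label{c1.5}
Let $0\le\ell<n$. If $\F\subseteq\{0,1\}^n$ satisfies $|A\cap B|\neq\ell$ for all\footnote{If the condition is imposed
only on distinct sets, discard the $\ell$-element members of $\F$. This adds at most $\binom{n}{\ell}$ to \eqref{e1.7}
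and does not affect the asymptotic statements.} $A,B\in\F$, then
\begin{equation} \label{e1.7}
|\F|\le K(n,\ell+1)+\Big(2^n\sum_{j<\ell}\binom{n}{j}\Big)^{1/2}.
\end{equation}
Hence, for fixed $\rho<\rho_0$ and $\ell\le\rho n$, the largest such family has $(1+o(1))\,K(n,\ell+1)$ members.
For $\ell=\lfloor n/4\rfloor$ this number is $2^{(H(5/8)+o(1))n}=(1.9378\ldots+o(1))^n$.
\end{cor}

\begin{rem} \label{r1.6}
In Section \ref{sec7} we recover the Frankl--Wilson bound up to a factor $6\sqrt{k}$, with no arithmetic hypothesis,
in a range that allows $\ell$ to be proportional to $n$.
\end{rem}

\begin{rem} \label{r1.7}
Two questions remain open. We do not know whether the inequality in part (ii) of Theorem \ref{t1.4} holds for all $p,p'$;
in general we prove only \eqref{e1.5}. Also, for a single family, \eqref{e1.7} does not determine the exponent
when $\rho_0<\ell/n<\frac12$.
\end{rem}

\subsection{Outline of the proof of Theorem \ref{main}} \label{subsec1.3}

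As in \cite{FR87} and \cite{DK}, we forbid an interval $[a,b]$ and remove one coordinate at a time, passing to one of
five pairs built from the sections of $\F$ and $\G$. In those papers the pair is chosen by a density increment
rule, and this costs a constant factor in the exponent.

We use instead an induction with an additive hypothesis. Suppose that the point $(x,y)$ is too large to be the pair of
measures of two families with all intersections below $a$, and that $(X,Y)$ is too large for two families with all
intersections above $b$. We show that $(x+X,y+Y)$ is then too large for two families that forbid $[a,b]$.
This is the ``splitting lemma'' of Section \ref{sec4}; the meaning of ``too large'' is fixed in Section~\ref{sec3}.

In the inductive step, the measures of the sections are written as the sum of a decreasing part with mean $(x,y)$ and an
increasing part with mean $(X,Y)$. Each part has its own admissible ways of removing the coordinate. All but one of
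the resulting combinations correspond to one of the five pairs. The decomposition has a free real parameter, and
a connectedness argument shows that the exceptional combination can be avoided.


\section{Background material} \label{sec2}

\subsection{General notation} \label{subsec2.1}

For integers $a\le b$, possibly negative, $[a,b]$ denotes the set of integers from $a$ to $b$. We allow $n=0$, with
$\{0,1\}^0=\{\emptyset\}$. We write $[n]^{<a}$ and $[n]^{\ge a}$ for the families of subsets of $[n]$ with fewer than $a$,
respectively at least $a$, elements. The relative entropy is
$D(x\,\|\,y)\coloneqq x\ln\frac{x}{y}+(1-x)\ln\frac{1-x}{1-y}$. A set $U\subseteq(0,\infty)^2$ is \emph{increasing} if
it contains, with each of its points, all points that are coordinatewise larger.

\subsection{Families of sets} \label{subsec2.2}

Following \cite{DK}, we write $(\F,\G)\in\Forb(n,I)$ if $\F,\G\subseteq\{0,1\}^n$ and no $A\in\F$, $B\in\G$ have
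$|A\cap B|\in I$. The pair is \emph{cross-$t$-intersecting} if $|A\cap B|\ge t$ for all such $A,B$. For $n\ge1$,
the \emph{sections} of $\F$ are the families $\F_0\coloneqq\{A\subseteq[n-1]:A\in\F\}$ and
$\F_1\coloneqq\{A\subseteq[n-1]:A\cup\{n\}\in\F\}$. We set $\F_\cup\coloneqq\F_0\cup\F_1$ and $\F_\cap\coloneqq\F_0\cap\F_1$.
The next fact, from \cite{FR87}, is immediate from the definitions.

\begin{fact} \label{f2.1}
Let $n\ge1$, let $a\le b$, and let $(\F,\G)\in\Forb(n,[a,b])$. Then
\begin{enumerate}
\item[(i)] $(\F_0,\G_\cup)$ and $(\F_\cup,\G_0)$ belong to $\Forb(n-1,[a,b])$;
\item[(ii)] $(\F_1,\G_1)$ belongs to $\Forb(n-1,[a-1,b-1])$;
\item[(iii)] $(\F_\cap,\G_1)$ and $(\F_1,\G_\cap)$ belong to $\Forb(n-1,[a-1,b])$.
\end{enumerate}
\end{fact}

We denote by $f,f_0,f_1,f_\cup,f_\cap$ the $\mu_p$-measures of $\F,\F_0,\F_1,\F_\cup,\F_\cap$, and by
$g,g_0,g_1,g_\cup,g_\cap$ the $\mu_{p'}$-measures of the corresponding families for $\G$. Thus
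\begin{equation} \label{e2.1}
f=qf_0+pf_1, \qquad g=q'g_0+p'g_1, \qquad f_\cup+f_\cap=f_0+f_1, \qquad g_\cup+g_\cap=g_0+g_1.
\end{equation}

\subsection{Binomial estimates} \label{subsec2.3}

For $0<r\le pn$, the Chernoff bound (see \cite[Theorem 4.5]{MU05}) gives
\begin{equation} \label{e2.2}
\mu_p\big([n]^{<r}\big)\le e^{-pn}\Big(\frac{epn}{r}\Big)^r\le\exp\Big(-\frac{(pn-r)^2}{2pn}\Big).
\end{equation}
For an integer $0<d<n$ and $p=d/n$, we have (see \cite[Lemma 4.7.1]{Ash65})
\begin{equation} \label{e2.3}
\binom{n}{d}p^dq^{n-d}\ge\frac{1}{\sqrt{8d}}.
\end{equation}
Let $\Phi$ be the standard normal distribution function. Zubkov and Serov \cite{ZS13} proved that, for integers $0<k<m$,
\begin{equation} \label{e2.4}
\mu_p\big([m]^{<k}\big)\le\Phi\big(\mathrm{sgn}(k-pm)\,z\big), \quad\text{where } z\coloneqq\sqrt{2mD(k/m\,\|\,p)}.
\end{equation}
Together with the standard estimate $1-\Phi(z)\ge e^{-z^2/2}/(\sqrt{2\pi}\,(1+z))$, this yields
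\begin{equation} \label{e2.5}
\mu_p\big([m]^{\ge k}\big)\ge\frac{e^{-z^2/2}}{\sqrt{2\pi}\,(1+z)}.
\end{equation}
Inequality \eqref{e2.5} also holds for $k=0$ and $k=m$, where its left-hand side is $1$ and $e^{-z^2/2}$ respectively.

\subsection{The theorems of Harper and Katona} \label{subsec2.4}

These are needed only for the uniform measure, in Subsection \ref{subsec6.2}. Katona's theorem \cite{Ka64} states that,
for $1\le t\le n$,
\begin{equation} \label{e2.6}
K(n,t)=\sum_{j\ge(n+t)/2}\binom{n}{j} \ \text{ if $n+t$ is even}, \qquad
K(n,t)=2\sum_{j\ge(n+t-1)/2}\binom{n-1}{j} \ \text{ otherwise}.
\end{equation}
In the \emph{simplicial order} on $\{0,1\}^n$, the set $A$ precedes $B$ if $|A|<|B|$, or if $|A|=|B|$ and
$\min(A\bigtriangleup B)\in A$. Write $N^r(\cdot)$ for the closed neighbourhood of radius $r$ in the Hamming metric.
Harper's theorem \cite{Ha66} (see \cite[\S 16]{Bo86}) states that if $\Ical$ is an initial segment of this order, then so
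is $N^r(\Ical)$, and $|N^r(\Ical)|\le|N^r(\mathcal{A})|$ for every $\mathcal{A}$ with $|\mathcal{A}|=|\Ical|$.
We use the following well-known consequence.

\begin{lem} \label{l2.2}
If $(\F,\G)$ is cross-$t$-intersecting, then so is the pair $(\Scal,\Scal')$ of final segments of the simplicial order with
$|\Scal|=|\F|$ and $|\Scal'|=|\G|$.
\end{lem}

\begin{proof}
We may assume that $t\ge1$. Let $\overline{\G}$ and $\Ical$ consist of the complements of the members of $\G$ and $\Scal'$,
respectively. Complementation reverses the order, so $\Ical$ is an initial segment. Since
$|A\bigtriangleup([n]\setminus B)|\ge|A\cap B|$, the family $N^{t-1}(\overline{\G})$ is disjoint from $\F$. By Harper's theorem,
$N^{t-1}(\Ical)$ is disjoint from $\Scal$. Let $A\in\Scal$ and $B\in\Scal'$. As $\Ical$ is closed under taking subsets, it
contains $A\setminus B$. Hence $|A\cap B|=|A\bigtriangleup(A\setminus B)|\ge t$.
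\end{proof}


\section{One-sided conditions} \label{sec3}

Fix $0<p\le p'<1$. In this section we describe regions of pairs of measures that are too large for each of the two
one-sided conditions, and we record how they behave when a coordinate is removed.

\subsection{Small intersections} \label{subsec3.1}

For integers $n\ge0$ and $a$, set
\begin{equation} \label{e3.1}
L_{n,a}\coloneqq\mu_p\big([n]^{<a}\big) \quad\text{ and }\quad
V_{n,a}\coloneqq\big\{(x,y)\in(0,\infty)^2: xy>L_{n,a}\big\}.
\end{equation}
These sets are open and increasing, and $V_{n,a}\subseteq V_{n,a-1}$. For $n\ge1$ we have
\begin{equation} \label{e3.2}
L_{n,a}=qL_{n-1,a}+pL_{n-1,a-1}.
\end{equation}

\begin{lem} \label{l3.1}
Let $n\ge1$, and let $x_0\ge x_1$ and $y_0\ge y_1$ be reals with $(qx_0+px_1,\,q'y_0+p'y_1)\in V_{n,a}$. Then
$(x_0,y_0)\in V_{n-1,a}$ or $(x_1,y_1)\in V_{n-1,a-1}$.
\end{lem}

\begin{proof}
Note that $x_0,y_0>0$. Replacing $x_1,y_1$ by their positive parts preserves the hypotheses and does not change the
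conclusion, so we may assume that $x_1,y_1\ge0$. Since $p\le p'$ and $y_0\ge y_1$,
\[ L_{n,a}<(qx_0+px_1)(qy_0+py_1)=qx_0y_0+px_1y_1-pq(x_0-x_1)(y_0-y_1)\le qx_0y_0+px_1y_1. \]
By \eqref{e3.2}, either $x_0y_0>L_{n-1,a}$ or $x_1y_1>L_{n-1,a-1}$.
\end{proof}

\subsection{Large intersections} \label{subsec3.2}

Here we will use two different choices of regions, so we list the properties that matter.

\begin{defn} \label{d3.2}
An \emph{upper system} is a collection $(U_{n,t})_{n\ge0,\,t\in\mathbb{Z}}$ of open increasing subsets of $(0,\infty)^2$ with
the following properties.
\begin{enumerate}
\item[(U1)] $U_{n,t}\subseteq U_{n,t+1}$.
\item[(U2)] If $t\le0$, then $U_{0,t}$ is disjoint from $(0,1]^2$.
\item[(U3)] If $n\ge1$, and $X_0\le X_1$ and $Y_0\le Y_1$ are reals with $(qX_0+pX_1,\,q'Y_0+p'Y_1)\in U_{n,t}$, then
\[ (X_0,Y_1)\in U_{n-1,t} \quad\text{or}\quad (X_1,Y_0)\in U_{n-1,t} \quad\text{or}\quad (X_1,Y_1)\in U_{n-1,t-1}. \]
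\end{enumerate}
\end{defn}

As in the proof of Lemma \ref{l3.1}, it suffices to check (U3) when $X_0,Y_0\ge0$ and $X_1,Y_1>0$.

\begin{lem} \label{l3.3}
Let $s\ge1$ and $\bar\kappa\coloneqq\max\{1,\kappa(s)\}$. Then the sets
\[ U_{n,t}\coloneqq\big\{(X,Y)\in(0,\infty)^2: XY>s^{-t}\bar\kappa^{\,n}\big\} \]
form an upper system.
\end{lem}

\begin{proof}
Only (U3) needs an argument. Put $c\coloneqq s^{-t}\bar\kappa^{\,n-1}$ and $z\coloneqq X_1Y_1$, and suppose that all three
conclusions fail, that is, $X_0Y_1\le c$, $X_1Y_0\le c$ and $z\le sc$. We must show that
$P\coloneqq(qX_0+pX_1)(q'Y_0+p'Y_1)$ is at most $c\bar\kappa$. If $z\le c$, then $P\le z\le c\bar\kappa$. Otherwise
$1<z/c\le s$. Since $X_0Y_0=(X_0Y_1)(X_1Y_0)/z\le c^2/z$, we obtain
\[ P\le pp'z+(pq'+qp')c+qq'\,\frac{c^2}{z}=c\,\kappa(z/c)\le c\bar\kappa, \]
because $\kappa$ is convex and $\kappa(1)=1$.
\end{proof}

\begin{rem} \label{r3.4}
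The one-sided estimates encoded in these lemmas are of a familiar kind. Lemma \ref{l3.3} is a two-point inequality in the
spirit of Talagrand's inductive proofs of concentration \cite{Ta95}. For $p=p'<\frac12$ and $s=q^2/p^2$, it corresponds to the
bound $(p/q)^{2t}$ for cross-$t$-intersecting pairs given by Frankl's random walk method \cite{Fr78,FLST14}.
For restricted cross intersections under the uniform measure, see also \cite{KS06}.
\end{rem}


\section{The splitting lemma} \label{sec4}

The following lemma is the core of the paper. The sum in its statement is the Minkowski sum; note that it is an increasing set.

\begin{lem}[Splitting lemma] \label{l4.1}
Let $0<p\le p'<1$, and let $(U_{n,t})$ be an upper system. If $n\ge0$ and $a\le b$ are integers and
$(\F,\G)\in\Forb(n,[a,b])$, then
\begin{equation} \label{e4.1}
\big(\mu_p(\F),\,\mu_{p'}(\G)\big)\notin V_{n,a}+U_{n,b+1}.
\end{equation}
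\end{lem}

\begin{proof}
We use induction on $n$, for all $a\le b$ simultaneously. Suppose that \eqref{e4.1} fails, and write
\[ f=x+X, \qquad g=y+Y, \qquad \text{with } (x,y)\in V_{n,a} \text{ and } (X,Y)\in U_{n,b+1}. \]

Let $n=0$. Since $f,g>0$, we have $\F=\G=\{\emptyset\}$ and $f=g=1$, so $x,y,X,Y\in(0,1)$. As $L_{0,a}=1$ for $a\ge1$, we get
$a\le0$. By (U2) we get $b\ge0$. Thus $|\emptyset\cap\emptyset|\in[a,b]$, which is a contradiction.

Now let $n\ge1$, and assume that the lemma holds for $n-1$. Let $T$ be the closed real unit interval. For $\theta\in T$ define
\[ c\coloneqq(1-\theta)\min\{f_0,f_1\}+\theta f_\cap, \qquad u\coloneqq f_0-c, \qquad v\coloneqq f_1-c. \]
Then $u,v\ge0$, $c\ge f_\cap$ and $f=c+qu+pv$. Set
\begin{equation} \label{e4.2}
x_0\coloneqq x+pu, \qquad x_1\coloneqq x-qu, \qquad X_0\coloneqq X-pv, \qquad X_1\coloneqq X+qv.
\end{equation}
We have $x_0\ge x_1$ and $qx_0+px_1=x$, and likewise $X_0\le X_1$ and $qX_0+pX_1=X$. Moreover,
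\begin{equation} \label{e4.3}
x_0+X_0=f_0, \qquad x_1+X_1=f_1, \qquad x_0+X_1=f_0+f_1-c\le f_\cup, \qquad x_1+X_0=c.
\end{equation}
With the same $\theta$, define $c',u',v',y_0,y_1,Y_0,Y_1$ in the same way from $\G,p',y,Y$. They satisfy
\begin{equation} \label{e4.4}
y_0+Y_0=g_0, \qquad y_1+Y_1=g_1, \qquad y_0+Y_1\le g_\cup, \qquad y_1+Y_0=c'.
\end{equation}
All these numbers depend continuously on $\theta$, so the following subsets of $T$ are relatively open:
\begin{align*}
I_0&\coloneqq\{\theta:(x_0,y_0)\in V_{n-1,a}\}, &
J_0&\coloneqq\{\theta:(X_0,Y_1)\in U_{n-1,b+1} \text{ or } (X_1,Y_0)\in U_{n-1,b+1}\},\\
I_1&\coloneqq\{\theta:(x_1,y_1)\in V_{n-1,a-1}\}, &
J_1&\coloneqq\{\theta:(X_1,Y_1)\in U_{n-1,b}\}.
\end{align*}
By Lemma \ref{l3.1} and (U3), we have $I_0\cup I_1=J_0\cup J_1=T$.

\begin{claim} \label{c4.2}
We have $I_0\cap J_0=\emptyset$, $I_1\cap J_1=\emptyset$ and $1\notin I_1\cap J_0$.
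\end{claim}

\begin{proof}[Proof of Claim \ref{c4.2}]
Each alternative contradicts the inductive hypothesis for one of the pairs in Fact~\ref{f2.1}; we use \eqref{e4.3} and
\eqref{e4.4} throughout.

Let $\theta\in I_0\cap J_0$. The point $(x_0,y_0)+(X_0,Y_1)$ is coordinatewise at most $(f_0,g_\cup)$, and
$(x_0,y_0)+(X_1,Y_0)$ is at most $(f_\cup,g_0)$. So $(f_0,g_\cup)$ or $(f_\cup,g_0)$ lies in $V_{n-1,a}+U_{n-1,b+1}$.
This is impossible by part (i) of Fact \ref{f2.1}.

Let $\theta\in I_1\cap J_1$. Then $(f_1,g_1)=(x_1,y_1)+(X_1,Y_1)$ lies in $V_{n-1,a-1}+U_{n-1,b}$, which is impossible by part (ii).

Finally, let $\theta=1$, so that $c=f_\cap$ and $c'=g_\cap$. Then $(x_1,y_1)+(X_0,Y_1)=(f_\cap,g_1)$ and
$(x_1,y_1)+(X_1,Y_0)=(f_1,g_\cap)$. If $1\in I_1\cap J_0$, then one of these points lies in $V_{n-1,a-1}+U_{n-1,b+1}$, which is
impossible by part (iii).
\end{proof}

By the claim, a point of $I_0\cap I_1$ would lie in neither $J_0$ nor $J_1$. Hence $I_0$ and $I_1$ are disjoint open sets that
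cover $T$, and one of them is empty because $T$ is connected. If $I_0=\emptyset$, then $1\in I_1$; so $1\notin J_1$, and
$1\in I_1\cap J_0$, contrary to the claim. Therefore $I_1=\emptyset$ and $I_0=T$. It follows that $J_0=\emptyset$ and $J_1=T$.

Now take $\theta=0$, for which $uv=u'v'=0$. Since $0\in J_1$, we have $(X_1,Y_1)\in U_{n-1,b}\subseteq U_{n-1,b+1}$. If $v=0$ or
$v'=0$, then $X_0=X_1$ or $Y_0=Y_1$, and so $0\in J_0$, which is false. Hence $u=u'=0$. But then
$(x_1,y_1)=(x_0,y_0)\in V_{n-1,a}\subseteq V_{n-1,a-1}$, so $0\in I_1$. This contradiction completes the induction.
\end{proof}


\section{Proof of the upper bound in Theorem \ref*{main}} \label{sec5}

We prove \eqref{e1.4} for an arbitrary forbidden interval. Set
\begin{equation} \label{e5.1}
W_{n,t}\coloneqq\inf_{s\ge1}\,s^{-t}\max\{1,\kappa(s)\}^n,
\end{equation}
so that $L=L_{n,\ell}$ and $W=W_{n,\ell+1}$.

\begin{prop} \label{p5.1}
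Let $0<p\le p'<1$ and $a\le b$. If $(\F,\G)\in\Forb(n,[a,b])$, then
\[ \sqrt{\mu_p(\F)\,\mu_{p'}(\G)}\le\sqrt{L_{n,a}}+\sqrt{W_{n,b+1}}. \]
\end{prop}

\begin{proof}
Suppose not. Then there is $s\ge1$ such that $\sqrt{fg}>\sqrt{L_{n,a}}+\sqrt{w}$, where
$w\coloneqq s^{-(b+1)}\max\{1,\kappa(s)\}^n$. Choose $\gamma\in(0,1)$ with $\gamma\sqrt{fg}>\sqrt{L_{n,a}}$ and
$(1-\gamma)\sqrt{fg}>\sqrt{w}$. Then $\gamma\,(f,g)\in V_{n,a}$, and $(1-\gamma)(f,g)\in U_{n,b+1}$ for the upper system of
Lemma \ref{l3.3}. This contradicts Lemma~\ref{l4.1}.
\end{proof}

The case $a=b=\ell$ is part (i) of Theorem \ref{main}. Next, $W_{n,n+1}=0$ because $\kappa(s)\le s$ for $s\ge1$. So the case
$[a,b]=[\ell,n]$ gives $M^<\le L$, and the pair $([n]^{<\ell},\{0,1\}^n)$ shows that $M^<=L$. The lower bound on $M^>$ is
proved in Section \ref{sec8}.

\begin{proof}[Proof of the inequality in Corollary \ref{c1.2}]
We may assume that $\ell\ge1$. By \eqref{e2.2}, $L\le\exp\big(-\frac{(pn-\ell)^2}{2pn}\big)$. Let $\nu\coloneqq\ell/(pn)\le1$ and
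$s\coloneqq e^\nu$. Since $p'\le\frac12$,
\[ \kappa(s)\le\frac{(q+ps)(1+s)}{2s}=\cosh^2(\nu/2)\,\big(1-(1-2p)\tanh(\nu/2)\big). \]
We have $\cosh^2(\nu/2)\le e^{\nu^2/4}$ and, by concavity, $\tanh(\nu/2)\ge\nu\tanh(1/2)\ge\nu^2/4$. Therefore
$\kappa(s)\le e^{p\nu^2/2}$, and $W\le\exp(-\nu\ell+pn\nu^2/2)=\exp\big(-\frac{\ell^2}{2pn}\big)$. Now use $M\le4\max\{L,W\}$.
\end{proof}


\section{Sparse and uniform measures} \label{sec6}

In this section we prove Theorem \ref{t1.4} and Corollary \ref{c1.5}.

\subsection{Sparse measures} \label{subsec6.1}

For small $p$ we can choose the coordinate so that the pair $(\F_1,\G_1)$ is never needed. The upper end of the forbidden
interval then stays fixed, which allows a direct comparison with $M^>$. The next lemma plays the role of the widening lemma
of \cite{DK}.

\begin{lem} \label{l6.1}
Let $0<p\le p'\le\frac12$, let $n\ge1$, and let $\F,\G\subseteq\{0,1\}^n$ satisfy $pf_1\le qf_0$ or $p'g_1\le q'g_0$. Then
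\[ fg\le qf_0g_\cup+pf_1g_\cap \quad\text{ or }\quad fg\le q'f_\cup g_0+p'f_\cap g_1. \]
\end{lem}

\begin{proof}
Put $u\coloneqq f_0-f_\cap$, $v\coloneqq f_1-f_\cap$, $u'\coloneqq g_0-g_\cap$ and $v'\coloneqq g_1-g_\cap$. By \eqref{e2.1},
\begin{align*}
\Delta&\coloneqq qf_0g_\cup+pf_1g_\cap-fg=qf_0\,(p'u'+q'v')-pf_1\,(q'u'+p'v'),\\
\Delta'&\coloneqq q'f_\cup g_0+p'f_\cap g_1-fg=q'g_0\,(pu+qv)-p'g_1\,(qu+pv).
\end{align*}
If $f_0\ge f_1$, then $\Delta\ge0$, because $qp'\ge pq'$ and $qq'\ge pp'$. So assume that $f_1>f_0$. Then $v>u$, and hence
$pu+qv\ge qu+pv$. If $p'g_1\le q'g_0$, this gives $\Delta'\ge0$. In the remaining case $p'g_1>q'g_0$, so $v'>u'$ and
$p'u'+q'v'\ge q'u'+p'v'$. The hypothesis now gives $pf_1\le qf_0$, and thus $\Delta\ge0$.
\end{proof}

Since $M^<=L$, part (i) of Theorem \ref{t1.4} is the case $\lambda=1$ of the following proposition.

\begin{prop} \label{p6.2}
Let $0<p\le p'\le\frac12$, and set $\lambda\coloneqq\max\big\{1,4\sqrt{pp'q'/q}\big\}$. Then $M\le M^>+\lambda^nL$.
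\end{prop}

\begin{proof}
Fix $\ell$, and let $M^>_n$ be the value of $M^>$ in dimension $n\ge0$. Adding an unused coordinate shows that
$M^>_{n-1}\le M^>_n$. We prove by induction on $n$ that, for $0\le a\le\ell$ and $(\F,\G)\in\Forb(n,[a,\ell])$,
\begin{equation} \label{e6.1}
fg\le M^>_n+\lambda^nL_{n,a}.
\end{equation}
This is clear if $a=0$ or $fg=0$, so let $a\ge1$ and $fg>0$. Call $i\in[n]$ \emph{heavy} if the sets containing $i$ carry more
than half of the measure of $\F$, and also more than half of the measure of $\G$.

\subsubsection*{Case 1: every coordinate is heavy} (This includes $n=0$.) The mean of $|A|$ under $\mu_p$ conditioned on $\F$ is at
least $n/2$. As $q/p\ge1$, Jensen's inequality gives
\[ f\,(q/p)^{n/2}\le\sum_{A\in\F}\mu_p(\{A\})\,(q/p)^{|A|}\le(2q)^n. \]
Thus $f\le(4pq)^{n/2}$, and similarly $g\le(4p'q')^{n/2}$. Since $L_{n,a}\ge q^n$, we get $fg\le(\lambda q)^n\le\lambda^nL_{n,a}$.

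\subsubsection*{Case 2: some coordinate is not heavy} After a permutation, this coordinate is $n$, and so Lemma~\ref{l6.1} applies.
By Fact \ref{f2.1} and the inductive hypothesis,
\begin{align*}
\max\{f_0g_\cup,\,f_\cup g_0\}&\le R_0\coloneqq M^>_{n-1}+\lambda^{n-1}L_{n-1,a},\\
\max\{f_1g_\cap,\,f_\cap g_1\}&\le R_1\coloneqq M^>_{n-1}+\lambda^{n-1}L_{n-1,a-1}.
\end{align*}
Since $R_1\le R_0$ and $p\le p'$, we have $q'R_0+p'R_1\le qR_0+pR_1$. Hence both alternatives in Lemma \ref{l6.1} give
$fg\le qR_0+pR_1$. By \eqref{e3.2} the right-hand side equals $M^>_{n-1}+\lambda^{n-1}L_{n,a}$, and \eqref{e6.1} follows.
\end{proof}

\begin{rem} \label{r6.3}
Fix $p\le p'\le\frac12$ with $p<\frac12$. Then $\lambda q<1$. Also $\lambda^nL\le(\lambda q)^n\sum_{j<\ell}\binom{n}{j}$ and
$M^>\ge(pp')^{\ell+1}$. So there is $c=c(p,p')>0$ such that $M=(1+o(1))M^>$ whenever $\ell\le cn$. In the range
$p'\le1/(\ell+2)$, Wu and Feng \cite{WF26} have shown that $M^>=(pp')^{\ell+1}$.
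\end{rem}

\subsection{The uniform measure} \label{subsec6.2}

Let $p=p'=\frac12$, and write $\mu$ for $\mu_{1/2}$. Let $U^*_{n,t}$ be the set of all $(X,Y)\in(0,\infty)^2$ for which there is
\emph{no} cross-$t$-intersecting pair $\F,\G\subseteq\{0,1\}^n$ with $\mu(\F)\ge X$ and $\mu(\G)\ge Y$.

\begin{lem} \label{l6.4}
The sets $U^*_{n,t}$ form an upper system.
\end{lem}

\begin{proof}
Each $U^*_{n,t}$ is obtained by removing finitely many closed boxes with a corner at the origin from $(0,\infty)^2$, so it is
open and increasing. Properties (U1) and (U2) are clear.

For (U3), let $0\le X_0\le X_1$ and $0\le Y_0\le Y_1$ with $X_1,Y_1>0$, and suppose that the three conclusions fail. In
particular $X_1,Y_1\le1$. For $0\le Z\le1$, let $\Scal(Z)$ be the shortest final segment of the simplicial order on
$\{0,1\}^{n-1}$ with measure at least $Z$; thus $\Scal(0)=\emptyset$. By Lemma \ref{l2.2}, the pair $(\Scal(X_1),\Scal(Y_1))$ is
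cross-$(t-1)$-intersecting, and the pairs $(\Scal(X_0),\Scal(Y_1))$ and $(\Scal(X_1),\Scal(Y_0))$ are cross-$t$-intersecting.
So is $(\Scal(X_0),\Scal(Y_0))$, because $\Scal(Y_0)\subseteq\Scal(Y_1)$. Hence the families $\F,\G\subseteq\{0,1\}^n$ with
sections $\F_i=\Scal(X_i)$ and $\G_i=\Scal(Y_i)$ are cross-$t$-intersecting. They show that
$\big(\frac{X_0+X_1}{2},\frac{Y_0+Y_1}{2}\big)\notin U^*_{n,t}$.
\end{proof}

\begin{proof}[Proof of part {\rm(ii)} of Theorem \ref{t1.4}]
Let $(\F,\G)\in\Forb(n,\{\ell\})$, and suppose that $\sqrt{fg}>\sqrt{L}+\sqrt{M^>}$. Choose $\gamma\in(0,1)$ with
$\gamma^2fg>L$ and $(1-\gamma)^2fg>M^>$. Then $\gamma\,(f,g)\in V_{n,\ell}$ and $(1-\gamma)(f,g)\in U^*_{n,\ell+1}$, contrary to
Lemma \ref{l4.1}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c1.5}]
Put $K\coloneqq K(n,\ell+1)$. If \eqref{e1.7} fails, then $\mu(\F)=x+X$ for some $x>\sqrt{L}$ and $X>2^{-n}K$. Clearly
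$(x,x)\in V_{n,\ell}$. Also $(X,X)\in U^*_{n,\ell+1}$: otherwise, by Lemma \ref{l2.2}, any two members of the final segment of size $K+1$
would meet in at least $\ell+1$ points, against the definition of $K$. This contradicts Lemma \ref{l4.1} for the pair $(\F,\F)$.

Now let $\ell\le\rho n$ with $\rho<\rho_0$. By \eqref{e2.6}, $K\ge2^{(H((1+\rho)/2)+o(1))n}$, with equality when
$\ell=\lfloor\rho n\rfloor$. The second term in \eqref{e1.7} is at most $2^{(1+H(\rho))n/2}$, which is exponentially smaller.
Finally, Katona's family has $K$ members and avoids $\ell$.
\end{proof}


\section{Families contained in a layer} \label{sec7}

With a suitable choice of the bias, Theorem \ref{main} determines the answer to the Erd\H{o}s--S\'os problem up to a factor
polynomial in $k$, in the range below. This range includes, for instance, $k=n/2$ and $\ell+1\le n/20$.

\begin{prop} \label{p7.1}
Let $0\le\ell<k\le n/2$ be integers, set $t\coloneqq\ell+1$, and assume that $k-t\ge2t\ln(en/t)$. If
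$\F,\G\subseteq\binom{[n]}{k}$ and $(\F,\G)\in\Forb(n,\{\ell\})$, then
\[ \sqrt{|\F|\,|\G|}\le6\sqrt{k}\,\binom{n}{k-\ell-1}. \]
On the other hand, some such pair has $\F=\G$ and $|\F|\ge\frac1k\binom{n}{k-\ell-1}$.
\end{prop}

\begin{proof}
Let $d\coloneqq k-t$ and $p=p'\coloneqq d/n<\frac12$. The choice $s=q^2/p^2$ gives $W\le(p/q)^{2t}$. Since $d\ge t$, we have
$d\ge2t\ln(en/t)\ge t\ln\big(en^2/(td)\big)$. So, by \eqref{e2.2},
\[ L\le e^{-d}(ed/t)^t\le(d/n)^{2t}\le(p/q)^{2t}. \]
Theorem \ref{main} now gives $\sqrt{|\F|\,|\G|}\;p^kq^{n-k}\le2(p/q)^t$. By \eqref{e2.3},
\[ \sqrt{|\F|\,|\G|}\le\frac{2}{p^dq^{n-d}}\le2\sqrt{8d}\,\binom{n}{d}\le6\sqrt{k}\,\binom{n}{d}. \]

For the second assertion we use Frankl's families \cite{Fr78}, namely
$\mathcal{A}_r\coloneqq\big\{A\in\binom{[n]}{k}:|A\cap[t+2r]|\ge t+r\big\}$ for $0\le r\le d$. Any two members of $\mathcal{A}_r$
meet in at least $t$ points. Associate with $A$ the walk whose $i$-th step is $+1$ if $i\in A$, and $-1$ otherwise.
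The union of the $\mathcal{A}_r$ consists of the $k$-element sets whose walk reaches height $t$. By the reflection principle, there
are $\binom{n}{d}$ such sets. As $d+1\le k$, some $\mathcal{A}_r$ has at least $\frac1k\binom{n}{d}$ members.
\end{proof}


\section{Optimality} \label{sec8}

It remains to prove the lower bound on $M^>$ in Theorem \ref{main}. For $s\ge1$ define the tilted biases
\[ p_s\coloneqq\frac{ps}{q+ps} \quad\text{ and }\quad p'_s\coloneqq\frac{p's}{q'+p's}. \]
For $m>0$ and $0\le k,k'\le m$, a direct computation gives
\begin{equation} \label{e8.1}
mD\big(\tfrac{k}{m}\,\big\|\,p\big)+mD\big(\tfrac{k'}{m}\,\big\|\,p'\big)
=(k+k'-m)\ln s-m\ln\kappa(s)+mD\big(\tfrac{k}{m}\,\big\|\,p_s\big)+mD\big(\tfrac{k'}{m}\,\big\|\,p'_s\big).
\end{equation}

\begin{lem} \label{l8.1}
Let $1\le t\le n$, and set $s_0\coloneqq\max\{1,qq'/(pp')\}$.
\begin{enumerate}
\item[(i)] If\, $t\le|1-p-p'|\,n$, then $W_{n,t}=s_0^{-t}$.
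\item[(ii)] If\, $|1-p-p'|\,n<t<n$, then there is a unique $s>s_0$ with $p_s+p'_s=1+\frac{t}{n}$, and
\[ W_{n,t}=s^{-t}\kappa(s)^n=\exp\big(-nD(p_s\,\|\,p)-nD(p'_s\,\|\,p')\big). \]
\item[(iii)] $W_{n,n}=(pp')^n$.
\end{enumerate}
\end{lem}

\begin{proof}
We have $\kappa(s)-1=(s-1)(pp's-qq')/s$. So $\kappa(s_0)=1$, and $W_{n,t}=\inf_{s\ge s_0}s^{-t}\kappa(s)^n$. The derivative of
$\ln(s^{-t}\kappa(s)^n)$ with respect to $\ln s$ is $n(p_s+p'_s-1)-t$, which is strictly increasing and tends to $n-t$. At $s=s_0$,
the pair $(p_s,p'_s)$ equals $(q',q)$ if $p+p'<1$, and $(p,p')$ otherwise; so the derivative there is $|1-p-p'|\,n-t$.
This locates the infimum in each case. The last formula in (ii) is \eqref{e8.1} with $m=n$, $k=np_s$ and $k'=np'_s$.
\end{proof}

If $m\le n$ and $k+k'\ge m+t$, then the families
\begin{equation} \label{e8.2}
\{A\subseteq[n]:|A\cap[m]|\ge k\} \quad\text{ and }\quad \{B\subseteq[n]:|B\cap[m]|\ge k'\}
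\end{equation}
are cross-$t$-intersecting. Hence the next proposition, with $t=\ell+1$, completes the proof of Theorem~\ref{main}.

\begin{prop} \label{p8.2}
Let $1\le t\le n$ and $E\coloneqq\ln(1/W_{n,t})$. There are integers $1\le m\le n$ and $0\le k,k'\le m$ with $k+k'\ge m+t$ such that
\[ \mu_p\big([m]^{\ge k}\big)\,\mu_{p'}\big([m]^{\ge k'}\big)\ge\frac{e^{-E}}{700\,(5+E)}. \]
\end{prop}

\begin{proof}
If $t=n$, take $m=k=k'=n$. Now let $t<n$, and let $s\ge s_0$ be the point where the infimum is attained in Lemma \ref{l8.1}.
We will choose $m,k,k'$ with $k+k'\ge m+t$ so that
\begin{equation} \label{e8.3}
(k+k'-m)\ln s-m\ln\kappa(s)=E, \qquad mD\big(\tfrac{k}{m}\,\big\|\,p_s\big)\le2, \qquad
mD\big(\tfrac{k'}{m}\,\big\|\,p'_s\big)\le2.
\end{equation}

\subsubsection*{Case 1: $t\le(1-p-p')n$} Here $\kappa(s)=1$, $p_s=q'$ and $p'_s=q$. Set $m^*\coloneqq t/(1-p-p')\le n$ and
\[ j\coloneqq\lfloor p'm^*\rfloor, \qquad j'\coloneqq\lfloor pm^*\rfloor, \qquad m\coloneqq t+j+j', \qquad
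k\coloneqq m-j, \qquad k'\coloneqq m-j'. \]
Then $m^*-2<m\le m^*$ and $k+k'=m+t$, which gives the identity in \eqref{e8.3}. Also $k=t+j'\le t+pm^*=q'm^*$ and
$m-k\le p'm^*$. Therefore
\[ mD\big(\tfrac{k}{m}\,\big\|\,q'\big)=k\ln\frac{k}{q'm}+(m-k)\ln\frac{m-k}{p'm}\le m\ln\frac{m^*}{m}\le m^*-m<2. \]
The estimate for $k'$ is symmetric.

\subsubsection*{Case 2: $t>(1-p-p')n$} Take $m\coloneqq n$. By Lemma \ref{l8.1}, either $np_s+np'_s=n+t$, or else $s=1$ and
$np_s+np'_s\ge n+t$. Let $k$ and $k'$ be integers nearest to $np_s$ and $np'_s$. In the first situation we break ties so that
$k+k'=n+t$. In the second we round halves upwards, so that $k+k'\ge n+t$. The identity in \eqref{e8.3} holds in both.
With $\eta\coloneqq\min\{np_s,\,n(1-p_s)\}$, we have $|k-np_s|\le\min\{\frac12,\eta\}$ and $np_s(1-p_s)\ge\eta/2$. The inequality
$D(x\,\|\,y)\le(x-y)^2/(y(1-y))$ then gives
\[ nD\big(\tfrac{k}{n}\,\big\|\,p_s\big)\le\frac{(k-np_s)^2}{np_s(1-p_s)}\le1, \]
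and similarly for $k'$.
\medskip

In both cases, put $z\coloneqq\sqrt{2mD(k/m\,\|\,p)}$ and $z'\coloneqq\sqrt{2mD(k'/m\,\|\,p')}$. By \eqref{e8.1} and \eqref{e8.3},
$z^2+z'^2\le2(E+4)$. Hence $(1+z)(1+z')\le2+z^2+z'^2\le2(E+5)$, and \eqref{e2.5} yields
\[ \mu_p\big([m]^{\ge k}\big)\,\mu_{p'}\big([m]^{\ge k'}\big)\ge\frac{e^{-E-4}}{4\pi\,(E+5)}. \]
Since $4\pi e^4<700$, the proof is complete.
\end{proof}

Finally, let $p=p'=\frac12$, and let $\ell/\sqrt{n}\to\infty$ with $\ell=o(n)$. Then $\tau=\ell$, and \eqref{e1.6} gives
$\ln(1/W)=(1+o(1))\,\ell^2/n$. By part (ii) of Theorem \ref{main}, $M\ge\exp\big(-(1+o(1))\frac{\tau^2}{2pn}\big)$.
So the constant $2$ in Corollary \ref{c1.2} cannot be decreased.


\end{document}
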